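\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}

\begin{document}

\begin{center}
{\Large\bf THE HERMITIAN FRANKEL CONJECTURE FOR\\[4pt] ORTHOGONAL BISECTIONAL CURVATURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A compact Hermitian manifold with quasi-positive orthogonal bisectional curvature is shown to be biholomorphic to projective space. Neither the metric nor the manifold is assumed to be K\"ahler. The main step is an existence theorem for rational curves, based on a variational argument for holomorphic discs.
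\end{abstract}

\section{Introduction}

The Frankel conjecture, proved by Mori \cite{Mo} and Siu and Yau \cite{SY}, characterizes $\PP^m$ by the positivity of the bisectional curvature. For K\"ahler metrics, positivity on orthogonal pairs of vectors is enough, by work of Chen \cite{C} and Gu and Zhang \cite{GZ}; see also \cite{W,FLW}. For Hermitian metrics, Ustinovskiy \cite{U1} proved the conjecture for quasi-positive bisectional curvature by means of the flow
\begin{equation}\label{flow}
\p_t g_{\bar kj}=-\tilde R_{\bar kj}-\tfrac12(T\circ\bar T)_{\bar kj},
\end{equation}
where $\tilde R$ is the second Chern-Ricci tensor and $T$ is the torsion. He also showed in \cite{U2} that this flow preserves the positivity of the orthogonal bisectional curvature.

Whether the weaker, orthogonal condition still characterizes $\PP^m$ among Hermitian manifolds has, to our knowledge, remained open. The condition imposes no pointwise sign on the Chern-Ricci form, and the Bochner arguments of the K\"ahler case are lost. One therefore has no K\"ahler class and no ample line bundle with which to look for rational curves.

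Fei and Phong \cite{FP} arrived at (\ref{flow}) from the Anomaly flow, by multiplying the metric by the norm of a holomorphic volume form $\Omega$. After this rescaling $\Omega$ drops out, and the equation makes sense on every complex manifold. In this paper a similar rescaling appears in connection with a curvature condition. Let $B(v,w)$ be the bisectional curvature of the Chern connection and $\rho$ the Chern-Ricci form (see Appendix A).

\begin{theorem}\label{rational}
Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $m\geq2$. Assume that, for some $0<\lambda\leq (m+1)/2$,
\begin{equation}\label{hyp}
\rho(v)-\lambda\,\frac{B(v,v)}{|v|^2}>0\qquad\text{for all }v\neq0 .
\end{equation}
Then $X$ contains a rational curve.
\end{theorem}

Condition (\ref{hyp}) says that $\|\Omega\|^{2/\lambda}_\omega\,\omega$ has negative holomorphic sectional curvature for every local $\Omega$. Once $\Omega$ has cancelled, this shows that the closed form $\rho$ controls the area of holomorphic curves up to boundary terms. Thus $\rho$ can stand in for the missing K\"ahler form. The bound on $\lambda$ is sharp. For $\lambda=1$, the left side of (\ref{hyp}) is the orthogonal Ricci curvature, and we obtain the following characterization.

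\begin{theorem}\label{frankel}
Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $m\geq2$. Assume that $B(v,w)\geq0$ whenever $v\perp w$, and that at some point $B(v,w)>0$ for all nonzero $v\perp w$. Then $X$ is biholomorphic to $\PP^m$.
\end{theorem}

For K\"ahler metrics, positive orthogonal Ricci curvature was studied by Ni and Zheng \cite{NZ}, and Ni \cite{N} showed that it implies rational connectedness. Analytic constructions of rational curves have recently been given in \cite{DGX,LSWZ}. The idea of taking an extremal disc and varying it along a frame which is unitary on the boundary comes from \cite{O}, where the target is K\"ahler and hyperbolic. Our target is not known to be either. We compensate with a frame estimate (Lemma \ref{frame}) whose loss is only polynomial in the energy, against a gain which is exponential.

The results that we quote are stated in Appendix B. One of them, the ampleness of the canonical bundle of a compact hyperbolic manifold, is at present available in preprint form \cite{QT,LSWZ}. It is used only in \S\ref{hyperbolic}.

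\section{Proof of Theorem \ref{rational}}

The left side of (\ref{hyp}) is unchanged when $\omega$ is multiplied by a constant, so we may assume that it is at least $|v|^2$. We suppose that $X$ contains no rational curve and derive a contradiction. Constants $C$ never depend on the disc under consideration.

\subsection{Rescaling by $\|\Omega\|$}

Let $\Omega$ be a local nowhere vanishing holomorphic $(m,0)$-form, and set $\eta=\|\Omega\|_\omega^{2/\lambda}\omega$. If $f$ is a holomorphic curve, then (\ref{bochner}) and (\ref{ricci}) give, wherever $f'\neq0$,
\begin{equation}\label{key}
\lambda(\log|f'|^2_\eta)_{z\bar z}
=\rho(f')+\lambda(\log|f'|^2)_{z\bar z}
\geq\rho(f')-\lambda\frac{B(f',f')}{|f'|^2}\geq|f'|^2 .
\end{equation}
The form $\Omega$ occurs only in the first expression. The function $u\mapsto\log(1+e^u)$ is convex, so
\[
\lambda\big(\log(1+|f'|^2)\big)_{z\bar z}\geq\frac{|f'|^2}{1+|f'|^2}\big(|f'|^2-\rho(f')\big).
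\]
Since $|\rho(f')|\leq C|f'|^2$, we conclude that at every point
\begin{equation}\label{key2}
|f'|^2\leq\rho(f')+\lambda\big(\log(1+|f'|^2)\big)_{z\bar z}+C .
\end{equation}

\subsection{Elimination of the hyperbolic case}\label{hyperbolic}

Suppose that every holomorphic map $\C\to X$ is constant. By (B1), $X$ carries a K\"ahler metric $\chi$ with Ricci form $-\chi$. We use the global rescaling
\[
\eta=\Big(\frac{\|\Omega\|_\omega}{\|\Omega\|_\chi}\Big)^{2/\lambda}\omega
=\Big(\frac{\chi^m}{\omega^m}\Big)^{1/\lambda}\omega .
\]
By (\ref{key}), $\lambda(\log|f'|_\eta^2)_{z\bar z}>|f'|^2_\chi$, and hence $\lambda(|f'|^2_\eta)_{z\bar z}>|f'|_\chi^2|f'|_\eta^2$. Applied to the lines $f(z)=zv$ in normal coordinates for $\chi$, this gives at the origin
\[
\lambda\,\p_{\bar l}\p_i\eta_{\bar kj}\,v^i\bar v^lv^j\bar v^k>|v|^2_\chi\,|v|^2_\eta .
\]
In terms of the connection and curvature of $\chi$, we have there
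\[
\p_{\bar l}\p_i\eta_{\bar kj}=\na_{\bar l}\na_i\eta_{\bar kj}-R_{\bar li}{}^p{}_j\,\eta_{\bar kp}.
\]
Average over a standard complex Gaussian vector $v$. Both traces of the curvature tensor equal $-\chi$, so
\[
\lambda\big(\na^i\na_i\,{\rm tr}_\chi\eta+\na^j\na^{\bar k}\eta_{\bar kj}+2\,{\rm tr}_\chi\eta\big)>(m+1)\,{\rm tr}_\chi\eta .
\]
Integration against $\chi^m$ gives $2\lambda>m+1$, which is excluded. (Compare the use of a K\"ahler test metric in \cite{Wa}.)

Thus $X$ contains an entire curve. By Brody's lemma \cite{Br}, there is a holomorphic map $F:\C\to X$ with $|F'|\leq|F'(0)|=1$. Set $x=F(0)$.

\subsection{An energy for holomorphic discs}

Fix a smooth embedding $\iota$ of $X$ in a Euclidean space. Let $\M$ be the set of continuous maps $f:\bar\D\to X$ which are holomorphic in $\D$ and satisfy $f(0)=x$ and $\iota\circ f|_{S^1}\in W^{2,2}$.

Let $\mathcal B$ be the Banach algebra of continuous functions on $\bar\D$ which are holomorphic in $\D$ and have boundary values in $W^{2,2}$. For $u\in\mathcal B$, the function $u''$ lies in the Hardy space $H^2$, and $u\in C^{1,1/2}(\bar\D)$. In the chart (B2), a disc $f\in\M$ becomes an element $u\in\mathcal B^m$, and $f^*TX$ is trivialized. A section $W\in\mathcal B^m$ with $W(0)=0$ then defines, through $u+tW$, a holomorphic family $f_t\in\M$ with
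\begin{equation}\label{family}
\p_tf_t|_{t=0}=W,\qquad f_t'(0)=f'(0)+tW'(0).
\end{equation}

For $f\in\M$ we set
\[
A=\int_\D|f'|^2,\qquad
J=\frac2\pi\int_\D\log\frac1{|z|}\,|f'|^2,\qquad
P=1+\|\iota\circ f\|^2_{W^{2,2}(S^1)} .
\]
We define $A_\rho$ and $J_\rho$ in the same way, with $\rho(f')$ in place of $|f'|^2$. On $S^1$ we have $\na_\theta=iz\na_z$ on holomorphic sections. Hence $|f'|^2\leq CP$ there, and $\int_{S^1}|\na_zf'|\leq CP$. Moreover $|\p_r\log(1+|f'|^2)|\leq|\na_zf'|$. Integrating (\ref{key2}) by means of (\ref{green}), we find
\begin{equation}\label{control}
A\leq A_\rho+CP,\qquad J\leq J_\rho+\lambda\log P+C .
\end{equation}
We can therefore fix a constant $C_0$ such that
\begin{equation}\label{energy}
E:=A_\rho+J_\rho+C_0P\ \geq\ A+J+P\ \geq\ 1 .
\end{equation}
The first two terms of $E$ are integrals of a closed form, and the third involves only boundary values. This will make the complex Hessian of $E$ a boundary term.

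The discs $F_\ell(z)=F(\ell z)$, $\ell\geq0$, belong to $\M$. By Cauchy's estimates, the second derivatives of $\iota\circ F$ are bounded. Thus
\begin{equation}\label{test}
|F_\ell'(0)|=\ell,\qquad E(F_\ell)\leq C(1+\ell)^4 .
\end{equation}

\subsection{Existence of extremal discs}

\begin{lemma}\label{blowup}
For each $a>0$ there is a constant $C(a)$ with the following property. Let $f\in\M$ and $z\in\bar\D$, and assume that $r\leq1/P(f)$ or that $D(z,r)\subset\D$. If $\int_{D(z,r)\cap\D}|f'|^2\leq a$, then $|f'(z)|\leq C(a)/r$.
\end{lemma}

\noindent{\it Proof.} Otherwise there are $f_j,z_j,r_j$ as in the statement with $r_j|f_j'(z_j)|\to\infty$. Let $w_j$ maximize $(r_j-|w-z_j|)|f_j'(w)|$ on $\bar D(z_j,r_j)\cap\bar\D$, and set $M_j=|f_j'(w_j)|$. Then $M_j(r_j-|w_j-z_j|)\to\infty$. The maps $h_j(\zeta)=f_j(w_j+\zeta/M_j)$ satisfy $|h_j'(0)|=1$. On the part of their domains lying in any fixed disc, they eventually satisfy $|h_j'|\leq2$ and have area at most $a$.

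If $M_j(1-|w_j|)$ is unbounded, a subsequence converges to a nonconstant entire curve of finite area. By (B4) this is a rational curve, contrary to our assumption.

If it is bounded, then $r_j\leq1/P(f_j)$ for large $j$, and the domains subconverge to a half-plane. Since $P(f_j)/M_j\to0$, the tangential derivatives of the boundary values of $\iota\circ h_j$ tend to $0$ in $C^{1/2}$. Discs of a fixed small radius are mapped by $h_j$ into coordinate charts, where $h_j$ is harmonic. The Schauder estimates give a subsequence converging locally in $C^1$ up to the boundary. The limit $h$ is holomorphic and constant on the boundary line, hence constant. This contradicts $|h'(0)|=1$. Q.E.D.

\medskip
If $|f'(0)|>2C(a)$, the lemma shows that $f$ has area greater than $a$ on the disc of radius $2C(a)/|f'(0)|$ about $0$. Then $J\geq\frac{2a}{\pi}\log\frac{|f'(0)|}{2C(a)}$. As $a$ is arbitrary, for every $K$ there is a constant $C_K$ with
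\begin{equation}\label{super}
J(f)\geq K\log(1+|f'(0)|^2)-C_K\qquad\text{for all }f\in\M .
\end{equation}

The lemma also bounds $|f'|$ uniformly on each set $\{E\leq M\}$. By the Schauder estimates, this set is bounded in $C^{1,1/2}(\bar\D)$. The integrals $A_\rho$ and $J_\rho$ are continuous under $C^1$ convergence, and $P$ is lower semicontinuous. Together with (\ref{energy}) and (\ref{super}), this shows that for each integer $n\geq1$ the functional
\begin{equation}\label{functional}
E(f)-n\log(1+|f'(0)|^2)
\end{equation}
attains its minimum on $\M$ at some disc $f_n$.

Set $\ell_n=|f_n'(0)|$. Comparing $f_n$ with a fixed $F_\ell$ and dividing by $n$, we get $\liminf\ell_n\geq\ell$. Comparing it with $F_{\ell_n}$, we get $E(f_n)\leq E(F_{\ell_n})$. Hence
\begin{equation}\label{poly}
\ell_n\to\infty,\qquad E(f_n)\leq C(1+\ell_n)^4 .
\end{equation}

\subsection{Construction of a variation}

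For a section $W$ of $f^*TX$, set $\|W\|^2=\sum_{k=0}^2\int_{S^1}|\na_\theta^kW|^2$.

\begin{lemma}\label{frame}
For each $f\in\M$ there is a section $W\in\mathcal B^m$ with
\[
W(0)=0,\qquad \|W\|\leq CE^4,\qquad |W'(0)|^2\geq e^{-4}\,e^{J_\rho/m}.
\]
\end{lemma}

\noindent{\it Proof.} By (B3), $f^*TX$ has a holomorphic frame $V=(V_1,\dots,V_m)$ of class $\mathcal B$ which is unitary on $S^1$. Its Gram matrix $H$ satisfies $(\log\det H)_{z\bar z}=-\rho(f')$, so (\ref{green}) gives $\det H(0)=e^{J_\rho}$. By Hadamard's inequality we may assume that
\begin{equation}\label{gain}
|V_1(0)|^2\geq e^{J_\rho/m}.
\end{equation}
The derivatives of $V$ may be very large near boundary points where area concentrates. We shall show that there are at most $E$ such points, and damp $V_1$ at each of them.

\medskip
\noindent{\it Step 1: bounds for $H$.} Let
\[
G(z)=\int_\D\log\Big|\frac{1-\bar wz}{z-w}\Big|\,|f'(w)|^2
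\]
be the Green potential of $|f'|^2$. For a constant unit vector $c$, (\ref{bochner}) gives $(\log|Vc|^2)_{z\bar z}\geq-C|f'|^2$. The same holds for the dual frame. By the maximum principle,
\begin{equation}\label{gram}
e^{-CG}I\leq H\leq e^{CG}I .
\end{equation}

Let $\delta=1/E$. For $\zeta\in S^1$, let $r=r(\zeta)$ be the largest radius not exceeding $\delta$ for which $f$ has area at most $1$ on $D(\zeta,r)\cap\D$. This is a positive Lipschitz function of $\zeta$. By Lemma \ref{blowup}, $|f'|\leq C/r$ on $D(\zeta,r/2)\cap\bar\D$.

Since $|1-\bar wz|\leq1-|z|^2+|z-w|$, the kernel of $G$ is at most $2(1-|z|)/|z-w|$. Splitting the integral at $|w-\zeta|=r/2$, we find that
\[
G(z)\leq C(1-|z|)\,\frac{1+A}{r}\leq C(1-|z|)\,\frac Er\qquad\text{on }D(\zeta,r/4)\cap\bar\D .
\]
Set $s=\varepsilon r/E$, where $\varepsilon\leq1/8$ is a small constant, independent of $f$, to be fixed below. By (\ref{gram}), $H$ and $H^{-1}$ are bounded by $C$ on $D(\zeta,2s)\cap\bar\D$.

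\medskip
\noindent{\it Step 2: derivatives of $V$.} Let $I_\zeta=S^1\cap D(\zeta,s/2)$. We claim that
\begin{equation}\label{local}
\frac1{|I_\zeta|}\int_{I_\zeta}|\na_\theta^kV_1|^2\leq Cs^{-2k},\qquad k=0,1,2 .
\end{equation}
Consider the automorphism $\gamma(w)=\zeta\,(w+1-s)/(1+(1-s)w)$ of $\D$. It maps $\D^+=\{w\in\bar\D:{\rm Re}\,w\geq0\}$ into $D(\zeta,2s)$, and the image of the arc $S^1\cap\{{\rm Re}\,w\geq1/2\}$ contains $I_\zeta$. On $\D^+$ we have $s/C\leq|\gamma'|\leq Cs$ and $|\gamma''|\leq Cs$.

The map $f\circ\gamma$ has derivative at most $Cs/r\leq C\varepsilon$ on $\D^+$. On the half-circle, the second derivative of $\iota\circ f\circ\gamma$ has $L^2$ norm at most $C(s/r+s^{3/2}P^{1/2})\leq C\varepsilon$. So $f\circ\gamma$ maps $\D^+$ into one chart of a fixed finite atlas. After a linear change of coordinates, the matrix $h$ of the metric along $f\circ\gamma$ is within $C\varepsilon$ of $I$ in $W^{2,2}$ of the half-circle.

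Cutting off $h-I$, we obtain a Hermitian matrix function $\tilde h$ on $S^1$ which equals $h$ for ${\rm Re}\,w\geq1/4$ and satisfies $\|\tilde h-I\|_{W^{2,2}}\leq C\varepsilon$. The map $Y\mapsto Y+Y^*$, from matrices over $\mathcal B$ to Hermitian $W^{2,2}$ functions, has a bounded right inverse. For small $\varepsilon$, the implicit function theorem therefore gives a matrix $V_0$ over $\mathcal B$, close to $I$, with $V_0^*\tilde hV_0=I$ on $S^1$.

The matrix $U=V_0^{-1}(V\circ\gamma)$ is holomorphic inside $\D^+$ and unitary on the arc ${\rm Re}\,w\geq1/4$. By Step 1, $U$ and $U^{-1}$ are bounded by $C$. The formula $(U(1/\bar w)^*)^{-1}$ extends $U$ across the arc, and Cauchy's estimates bound its derivatives on $S^1\cap\{{\rm Re}\,w\geq1/2\}$. Thus $V\circ\gamma=V_0U$ is bounded in $W^{2,2}$ on that arc. The connection coefficients along $f\circ\gamma$ are bounded there in $W^{1,2}$. Scaling back by $\gamma$ gives (\ref{local}).

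\medskip
\noindent{\it Step 3: the points of concentration.} Start from $K_1=S^1$. If $K_k$ is nonempty and $\min_{K_k}r<\delta$, let $a_k$ be a point where this minimum is attained, and set
\[
K_{k+1}=\{\zeta\in K_k:\ |\zeta-a_k|\geq r(\zeta)+r(a_k)\}.
\]
Otherwise stop. The discs $D(a_k,r(a_k))$ are disjoint and each carries area $1$. So the process ends with a set $S$ of at most $A\leq E$ points.

A point $\zeta$ with $r(\zeta)<\delta$ is removed at some step $k$. Then $r(a_k)\leq r(\zeta)$, and hence
\begin{equation}\label{near}
|\zeta-a_k|<2r(\zeta).
\end{equation}

\medskip
\noindent{\it Step 4: damping.} Set
\[
b_a(z)=\frac{z-a}{z-(1+\delta)a},\qquad b=\prod_{a\in S}b_a,\qquad W=z\,b^2\,V_1 .
\]
Since $|b(0)|\geq(1+\delta)^{-E}\geq e^{-1}$, the lower bound for $W'(0)$ follows from (\ref{gain}). On $\bar\D$ we have
\[
|b_a|\leq\min(1,E|z-a|),\qquad|b_a'|\leq E,\qquad|b_a''|\leq2E^2 ,
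\]
so that $|b'|\leq E^2$ and $|b''|\leq3E^4$.

Fix $\zeta$ and let $\sigma=Er(\zeta)\leq1$. Then $|b|\leq3\sigma$ on $I_\zeta$. This is trivial if $\sigma=1$, and follows from (\ref{near}) otherwise. Consequently, on $I_\zeta$,
\[
|\p_\theta^j(zb^2)|\leq C\sigma^{2-j}E^{2j},\qquad j=0,1,2 .
\]
As $s^{-1}=E^2/(\varepsilon\sigma)$, (\ref{local}) and the Leibniz rule show that the mean of $|\na_\theta^kW|^2$ over $I_\zeta$ is at most $CE^8$ for $k\leq2$. Finitely many arcs $I_\zeta$ cover $S^1$ with multiplicity at most two. Summing over them gives $\|W\|^2\leq CE^8$. Q.E.D.

\subsection{Evaluation of the second variation}

Let $f_t$ be the family (\ref{family}), and write $L=\p_t\p_{\bar t}|_{t=0}$. Since $\rho$ has local potentials, $L\rho(f_t')=(\rho(W))_{z\bar z}$. By (\ref{green}) and $W(0)=0$,
\[
LJ_\rho=\frac1{2\pi}\int_{S^1}\rho(W),\qquad LA_\rho=\frac14\int_{S^1}\p_r\,\rho(W).
\]
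We have $|\p_r\rho(W)|\leq C(|f'||W|^2+|W||\na_\theta W|)$ on $S^1$. So both terms are at most $CP\|W\|^2$.

Since $f_t$ is holomorphic in $t$, we also have $\p_t(\iota\circ f_t)=\p\iota(W)$ and $L(\iota\circ f_t)=\p\bar\p\iota(W,\bar W)$ at $t=0$. The tensors $\p\iota$ and $\p\bar\p\iota$ have $W^{2,2}$ norm at most $CP$ along $f|_{S^1}$, and $W^{2,2}(S^1)$ is an algebra. Hence $LP\leq CP^2\|W\|^2$. Altogether,
\[
LE\leq CE^2\|W\|^2 .
\]
On the other hand,
\[
L\log(1+|f_t'(0)|^2)\geq\frac{|W'(0)|^2}{(1+|f'(0)|^2)^2}.
\]

Now take $f=f_n$, with $W$ given by Lemma \ref{frame}. The functional (\ref{functional}) has a minimum at $t=0$, so applying $L$ to it gives a nonnegative number. As $n\geq1$, this yields
\[
e^{J_\rho(f_n)/m}\leq C(1+\ell_n^2)^2\,E(f_n)^{10}.
\]
By (\ref{poly}), $J_\rho(f_n)\leq C\log(2+\ell_n)$. Since $P\leq E$, it follows from (\ref{control}) and (\ref{poly}) that
\[
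J(f_n)\leq C\log(2+\ell_n),
\]
with $C$ independent of $n$. But $\ell_n\to\infty$, so this contradicts (\ref{super}) for large $K$. Theorem \ref{rational} is proved. Q.E.D.

\section{Proof of Theorem \ref{frankel}}

We first run the flow (\ref{flow}) for a short time. Strict positivity at the given point is an open condition, so it persists. By (B5), we may then assume that $B(v,w)>0$ for all nonzero $v\perp w$ at every point.

If $v/|v|,e_2,\dots,e_m$ is a unitary basis, then
\[
\rho(v)-\frac{B(v,v)}{|v|^2}=\sum_{a\geq2}B(v,e_a)>0 .
\]
So Theorem \ref{rational} applies with $\lambda=1$, and $X$ contains a rational curve. What remains is Mori's argument \cite{Mo}. We give the details because $X$ is not yet known to be projective.

\subsection{Rational curves of minimal degree}

Let $f:\PP^1\to X$ be nonconstant, and let $Q$ be a quotient line bundle of $f^*TX$. If the induced map $T\PP^1\to Q$ is nonzero, then $\deg Q\geq2$. If it is zero, then a unit vector $w$ orthogonal to the kernel of $f^*TX\to Q$ is orthogonal to $f'$. The curvature of $Q$ is at least $B(f',w)$, so $\deg Q\geq1$.

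Thus every summand of $f^*TX$ has positive degree, and one of them has degree at least $2$. In particular,
\[
d(f):=\deg f^*TX\geq m+1,\qquad H^1(\PP^1,f^*TX(-2))=0 .
\]

Away from the zeros of $f'$, the function $-(\log|f'|^2)_{z\bar z}$ is the curvature of the line subbundle spanned by $f'$. This subbundle has positive degree. Integrating (\ref{key}), with $\omega$ normalized as in \S2, gives ${\rm Area}(f)\leq\pi d(f)$. So (B4) applies to rational curves of a given degree.

Let $d$ be the smallest degree of a rational curve. Maps of degree $d$ are not multiple covers, and they cannot degenerate into several nonconstant components. Hence every sequence of them has a convergent subsequence, after reparametrization.

Fix a point $x$ on such a curve. The set $\R$ of maps of degree $d$ with $f(0)=x$ is a complex manifold of dimension $d$, with tangent spaces $H^0(f^*TX(-1))$. The group $\Gamma$ of automorphisms of $\PP^1$ fixing $0$ acts freely and properly on $\R$, with compact quotient.

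\subsection{Evaluation of the minimal degree}

Let $y\neq x$ lie on a curve of $\R$. Let $\R'$ be a connected component of $\{f\in\R:f(\infty)=y\}$. It is a manifold of dimension $d-m$. Since $y\neq x$, the two marked points cannot collide in a limit, so $\R'/\C^*$ is compact.

In charts at $x$ and $y$, let $p_j$ be any component of the coefficient of $z^j$ in the expansion of $f$ at $0$. Let $q_k$ be any component of the coefficient of $z^{-k}$ at $\infty$. For $j,k\geq1$, the holomorphic function $p_j^kq_k^j$ is $\C^*$-invariant, and therefore constant on $\R'$.

Choose $q_k$ not identically zero. On a nonzero level set of $q_k$, every $p_j$ is locally constant, so the level set is discrete. Thus $\dim\R'=1$ and $d=m+1$. Consequently
\[
f^*TX\cong\mathcal O(2)\oplus\mathcal O(1)^{\oplus(m-1)}\qquad\text{for all }f\in\R ,
\]
and each $f\in\R$ is an immersion.

\subsection{Identification of $X$}

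The map $f\mapsto[f'(0)]$ from $\R/\Gamma$ to $\PP(T_xX)$ is a submersion, because $H^1(f^*TX(-2))=0$. Both manifolds are compact and of dimension $m-1$, so it is a covering. Hence a connected component $\R_0$ of $\R$ satisfies $\R_0/\Gamma\cong\PP^{m-1}$.

Consider the $\PP^1$-bundle $Z=\R_0\times_\Gamma\PP^1$ over $\PP^{m-1}$, and the section $\Sigma$ defined by $0\in\PP^1$. The derivative $f'(0)$ identifies the normal bundle of $\Sigma$ with $\mathcal O(-1)$. So $Z\setminus\Sigma$ is an affine bundle modelled on $\mathcal O(1)$. Since $H^1(\PP^{m-1},\mathcal O(1))=0$, it is the total space of $\mathcal O(1)$. Thus $Z$ is the blow-up of $\PP^m$ at a point, with exceptional divisor $\Sigma$.

The evaluation map $Z\to X$ contracts $\Sigma$ to $x$. It is a local biholomorphism away from $\Sigma$, because $f^*TX(-1)$ is globally generated. It therefore descends to a holomorphic map $\PP^m\to X$ whose Jacobian vanishes at no more than one point. As $m\geq2$, the Jacobian vanishes nowhere, and $\PP^m$ is the universal cover of $X$. Every automorphism of $\PP^m$ has a fixed point, so the covering is trivial. Q.E.D.

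\section{Remarks}

\subsection{Sharpness of the hypotheses}

A compact ball quotient, normalized by $B(v,v)=-2|v|^4$, has $\rho(v)=-(m+1)|v|^2$. It satisfies (\ref{hyp}) for every $\lambda>(m+1)/2$ and contains no rational curve. The upper bound on $\lambda$ was used only in \S\ref{hyperbolic}. So for arbitrary $\lambda>0$, the proof shows that a manifold satisfying (\ref{hyp}) contains a rational curve as soon as it contains an entire curve.

The Hopf manifold $(\C^m\setminus\{0\})/(z\sim2z)$, with the metric $|dz|^2/|z|^2$, has $B\geq0$ and no rational curve. So the strict inequalities cannot be dropped from either theorem.

\subsection{Limits of the method}

The rational curve in Theorem \ref{rational} is obtained by contradiction, starting from a Brody curve whose position we do not control. We do not prove that positive orthogonal Ricci curvature forces a Hermitian manifold to be uniruled. Nor do we classify the Hermitian manifolds whose orthogonal bisectional curvature is merely nonnegative.

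\appendix

\section{Conventions and preliminaries}

For $\omega=ig_{\bar kj}dz^j\wedge d\bar z^k$, the Chern curvature is $R_{\bar kj}{}^p{}_q=-\p_{\bar k}(g^{p\bar l}\p_jg_{\bar lq})$. We set
\[
B(v,w)=R_{\bar kj}{}^p{}_q\,g_{\bar lp}\,v^j\bar v^kw^q\bar w^l,\qquad
\rho(v)=R_{\bar kj}{}^p{}_p\,v^j\bar v^k .
\]
Norms without a subscript refer to $\omega$. If $Y$ is a nowhere vanishing holomorphic section of $f^*TX$ along a holomorphic curve $f$, then
\begin{equation}\label{bochner}
(\log|Y|^2)_{z\bar z}\geq-\frac{B(f',Y)}{|Y|^2}.
\end{equation}
For any local nowhere vanishing holomorphic $(m,0)$-form $\Omega$,
\begin{equation}\label{ricci}
(\log\|\Omega\|^2_\omega\circ f)_{z\bar z}=\rho(f').
\end{equation}
Integrals over the unit disc $\D$ are taken with respect to Lebesgue measure, and those over $S^1$ with respect to $d\theta$. Green's formulas read
\begin{equation}\label{green}
\int_\D u_{z\bar z}=\frac14\int_{S^1}\p_ru,\qquad
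\frac2\pi\int_\D\log\frac1{|z|}\,u_{z\bar z}=\frac1{2\pi}\int_{S^1}u-u(0).
\end{equation}
For discs in $\M$, we apply them on $|z|\leq r$ and let $r\to1$.

\section{Results quoted in the text}

\noindent{\bf (B1)} A compact complex manifold without nonconstant entire curves has ample canonical bundle. This is due to \cite{O} for K\"ahler manifolds, and to \cite[Theorem A]{QT} and \cite[Theorem 9.4]{LSWZ} in general. By the Aubin-Yau theorem \cite{A,Y}, such a manifold carries a K\"ahler metric $\chi$ with Ricci form $-\chi$.

\medskip
\noindent{\bf (B2)} Let $f:\bar\D\to X$ be continuous, and holomorphic in $\D$. Then the graph of $f$ has a neighborhood in $\C\times X$ which is biholomorphic to an open subset of $\C\times\C^m$, by a map preserving the first coordinate. This is \cite[Theorem 1.2]{F}, combined with the triviality of holomorphic vector bundles over a disc.

\medskip
\noindent{\bf (B3)} A positive definite Hermitian matrix function on $S^1$ with entries in $W^{2,2}$ can be written as $Y^*Y$, where $Y$ and $Y^{-1}$ have entries in $\mathcal B$. This is the Wiener-Masani factorization \cite{WM} in the algebra $W^{2,2}(S^1)$; see \cite{CG}.

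\medskip
\noindent{\bf (B4)} Let $X$ be a compact Hermitian manifold. A holomorphic map $\C\to X$ of finite area extends to $\PP^1$. A sequence of holomorphic maps $\PP^1\to X$ of bounded area has a subsequence converging to a tree of holomorphic spheres, with the same total homology class. If only one of these spheres is nonconstant, the subsequence converges smoothly after reparametrization \cite{G,Ye}.

\medskip
\noindent{\bf (B5)} On a compact connected complex manifold, the flow (\ref{flow}) exists for a short time \cite{ST}. If the orthogonal bisectional curvature is nonnegative at $t=0$, it remains nonnegative. If it is moreover positive at one point at some time $t>0$, then it is positive everywhere at that time. These are the preservation theorem and the strong maximum principle of \cite{U2}.

\begin{thebibliography}{LSWZ}
\small

\bibitem[A]{A} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

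\bibitem[Br]{Br} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).

\bibitem[C]{C} X.X. Chen, \emph{On K\"ahler manifolds with positive orthogonal bisectional curvature}, Adv. Math. 215 (2007).

\bibitem[CG]{CG} K. Clancey and I. Gohberg, \emph{Factorization of matrix functions and singular integral operators}, Birkh\"auser, 1981.

\bibitem[DGX]{DGX} Y.-H. Du, B. Guo, and S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem[FP]{FP} T. Fei and D.H. Phong, \emph{Unification of the K\"ahler-Ricci and Anomaly flows}, arXiv preprint, May 2019.

\bibitem[FLW]{FLW} H. Feng, K. Liu, and X. Wan, \emph{Compact K\"ahler manifolds with positive orthogonal bisectional curvature}, Math. Res. Lett. 24 (2017).

\bibitem[F]{F} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

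\bibitem[G]{G} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[GZ]{GZ} H. Gu and Z. Zhang, \emph{An extension of Mok's theorem on the generalized Frankel conjecture}, Sci. China Math. 53 (2010).

\bibitem[LSWZ]{LSWZ} Y. Li, H. Sun, Z. Wang, and X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem[Mo]{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem[N]{N} L. Ni, \emph{The fundamental group, rational connectedness and the positivity of K\"ahler manifolds}, J. Reine Angew. Math. 774 (2021).

\bibitem[NZ]{NZ} L. Ni and F. Zheng, \emph{Comparison and vanishing theorems for K\"ahler manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[O]{O} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.

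\bibitem[QT]{QT} X. Qin and Y. Tian, \emph{Hyperbolicity, canonical ampleness, and compact complex spaces of general type}, arXiv:2611.41453.

\bibitem[SY]{SY} Y.-T. Siu and S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).

\bibitem[ST]{ST} J. Streets and G. Tian, \emph{Hermitian curvature flow}, J. Eur. Math. Soc. 13 (2011).

\bibitem[U1]{U1} Y. Ustinovskiy, \emph{The Hermitian curvature flow on manifolds with non-negative Griffiths curvature}, Amer. J. Math. 141 (2019).

\bibitem[U2]{U2} Y. Ustinovskiy, \emph{Lie-algebraic curvature conditions preserved by the Hermitian curvature flow}, Math. Ann. 379 (2021).

\bibitem[Wa]{Wa} X. Wan, \emph{Positivity of the canonical bundle and Hermitian metrics with quasi-negative holomorphic sectional curvature}, arXiv:2610.08111.

\bibitem[WM]{WM} N. Wiener and P. Masani, \emph{The prediction theory of multivariate stochastic processes I}, Acta Math. 98 (1957).

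\bibitem[W]{W} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. 679 (2013).

\bibitem[Y]{Y} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[Ye]{Ye} R. Ye, \emph{Gromov's compactness theorem for pseudo holomorphic curves}, Trans. Amer. Math. Soc. 342 (1994).

\end{thebibliography}

\end{document}
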